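# The ending lamination space of a closed surface of genus at least four is not a Nöbeling space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hensel and Przytycki conjectured that the ending lamination space of a closed surface of genus $g$ is the Nöbeling space of dimension $3g-4$. We disprove this for every $g\ge4$: the space contains a compact set of dimension at least $3g-3$, and it is not a Nöbeling space of any dimension. We also prove that its dimension is at most $4g-7$ for $g\ge 3$. The dimension is therefore $5$ in genus three and $9$ in genus four.

## 1. Introduction

Let $S$ be a closed orientable surface of genus $g\ge3$, and put
$$\xi=3g-3,\qquad n=\xi-1 .$$
The curve complex $\mathcal C$ of $S$ has dimension $n$. It is hyperbolic [MM1], and its Gromov boundary is the space $\mathcal{EL}$ of ending laminations [Kl].

The Nöbeling space $N_k$ is the set of points of $\mathbb R^{2k+1}$ with at most $k$ rational coordinates. It has dimension $k$. Bestvina and Bromberg asked in 2005 whether ending lamination spaces are Nöbeling spaces (see the introduction of [Ga]). Hensel and Przytycki [HP, Conjecture 1.1] conjectured that for genus $g$ with $p$ punctures one obtains $N_{3g+p-4}$. They proved this for the five-punctured sphere and the twice-punctured torus, and Gabai [Ga] proved it for all punctured spheres.

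For our closed surface $S$, the best previous results are the following.

* Gabai [Ga] proved that $\mathcal{EL}$ is $(n-1)$-connected and locally $(n-1)$-connected, as the conjecture predicts. His work gives $3g-4\le\dim\mathcal{EL}\le4g-5$.
* Hamenstädt [Ham] improved the upper bound to $\operatorname{vcd}\operatorname{Mod}(S)-1=4g-6$. She expects this bound to be sharp.
* Bestvina and Bromberg [BB] proved $\operatorname{asdim}\mathcal C\le4g-4$. Kopreski [Ko] proved the lower bound $2g-1$ for $\mathcal C$ and for every hyperbolic cocompact arc and curve model on $S$. His method, combined with Gabai's connectivity theorem, gives $3g-3$.

We prove the following.

**Theorem A.** *Let $g\ge4$. Then $\mathcal{EL}$ contains a compact set of covering dimension at least $3g-3$, and $\check H^{3g-4}(\mathcal{EL};\mathbb F_2)\ne0$. Consequently $\mathcal{EL}$ is not homeomorphic to any Nöbeling space.*

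**Theorem B.** *Let $g\ge3$. Then $\dim\mathcal{EL}\le4g-7$. The dimension equals $5$ for $g=3$ and $9$ for $g=4$.*

**Corollary C.** *For $g\ge4$, the curve graph and every hyperbolic cocompact arc and curve model on $S$ have asymptotic dimension at least $3g-2$.*

So the Hensel–Przytycki conjecture is false, the question of Bestvina and Bromberg has a negative answer, and the bound $4g-6$ is not sharp for any $g\ge3$. We do not determine the exact dimension for $g\ge5$.

**Method.** The key idea of [Ko] is to study a non-proper hyperbolic graph through compact subsets of its boundary, whose cones sit inside the graph. We use this idea to deduce Corollary C from Theorem A. To obtain the compact set of Theorem A, we construct a cone, as an infinite chain in Teichmüller space, and take its limit set.

The new ingredient is the family of fixed sets of reflections of $S$. These are middle-dimensional submanifolds of Teichmüller space with bounded image in $\mathcal C$. A maximum principle (§3) shows that, for $g\ge4$, they freely account for all middle-dimensional cycles with bounded image (§4). This lets us build a cycle that intersects one of them and has zero intersection with all the others. Sliding that cycle along the fixed set produces the extra dimension (§§5–6). The same fixed sets give the upper bound (§7).

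## 2. Preliminaries

Coefficients are in $\mathbb F=\mathbb F_2$, except in §7. Let $G$ be the kernel of the action of $\operatorname{Mod}(S)$ on $H_1(S;\mathbb Z/3)$. It is torsion-free, and an element of $G$ preserving a multicurve fixes each of its components [Iv1]. Write $G_c$ for the stabilizer of a curve $c$.

### 2.1 Reflections and the thick part

A *reflection* is the mapping class $r$ of an orientation-reversing involution with nonempty fixed set. The fixed set is a multicurve, whose components are the *ovals* of $r$. Let $\mathcal R$ be the set of reflections, and $G_r$ the centralizer of $r$ in $G$. A superscript $r$ denotes a fixed set.

Fix a small $\varepsilon>0$. Let $X$ be the part of Teichmüller space where every curve $x$ has length $\ell_x\ge\varepsilon$. For a multicurve $\sigma$, possibly empty, let $X_\sigma\subset X$ be the face where $\ell_x=\varepsilon$ for all $x\in\sigma$. We use these standard facts [Har; Iv2, §5].

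**(T1)** The extended mapping class group acts properly and cocompactly on $X$. Each $X_\sigma$ is a contractible manifold with corners of dimension $2\xi-|\sigma|$, with boundary $\bigcup_{\tau\supsetneq\sigma}X_\tau$. If $r\sigma=\sigma$, then $X_\sigma^r$ is a contractible manifold with boundary $(\partial X_\sigma)^r$. Its dimension is $\xi$ minus the number of $r$-orbits in $\sigma$.

**(T2)** The map $\partial X_\sigma\to\operatorname{Lk}\sigma$ with barycentric coordinates proportional to $\max(0,2\varepsilon-\ell_x)$ is equivariant and is a homotopy equivalence. If $r\sigma=\sigma$, it restricts to a homotopy equivalence $\partial X^r_\sigma\to(\operatorname{Lk}\sigma)^r$. Here $\operatorname{Lk}\emptyset=\mathcal C$.

**(T3)** The reduced homology of $\mathcal C$ is concentrated in degree $2g-2$. That of each vertex link is concentrated in degree $2g-3$.

The assertions about fixed sets have the same proofs as the others. One uses Fenchel–Nielsen coordinates for an $r$-invariant pants decomposition, an $r$-invariant flow that lengthens short curves, and the nerve theorem.

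Fix an invariant triangulation of $X$ in which the faces are subcomplexes, and subdivide it barycentrically. The sets $X^r$ then form a locally finite family of subcomplexes. There are finitely many $G$-orbits of pairs $(r,e)$ with $e$ a simplex of $X^r$. In particular, $G_r$ acts freely and cocompactly on $X^r$.

### 2.2 Coarse geometry

Fix a complete marking $\mu$ and a base curve $o$ of $\mu$. Write each simplex $e$ of $X$ as $\gamma e_0$, with $\gamma\in G$ and $e_0$ in a fixed finite set of orbit representatives. Put $\mu(e)=\gamma\mu$ and $\pi(e)=\gamma o$. The sets $\pi(X_x)$ and $\pi(X^r)$ lie within a uniform distance of $x$ and of the ovals of $r$, respectively.

Write $|v|=d_{\mathcal C}(o,v)$, and write $(u|v)$ for the Gromov product at $o$ on $\mathcal C\cup\mathcal{EL}$. Fix an integer $\delta_0$ with
$$(u|w)\ge\min\{(u|v),(v|w)\}-\delta_0 .$$
Functions on $\mathcal C$ are applied to simplices through $\pi$. Put $B_R=\{e:|e|\le R\}$. The symbol $O(1)$ denotes a quantity bounded in terms of $S$ and our fixed choices.

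The function $(\cdot|z)$ is coarsely Lipschitz, and coarsely nondecreasing along geodesics issuing from $o$. If $u$ lies on a geodesic from $v$ to $v'$, then
$$\min\{(v|z),(v'|z)\}-O(1)\le(u|z)\le\max\{(v|z),(v'|z)\}+O(1).\tag{1}$$

We need four facts about subsurface projections $d_Y$. Subsurfaces are connected and essential, and may be annuli.

**(M1)** The projections of $\mu(e)$ are uniformly coarsely Lipschitz on $X$. If every vertex of a geodesic in $\mathcal C$ cuts a proper subsurface $Y$, then the geodesic has $Y$-projection of diameter $O(1)$ [MM2].

**(M2)** If $\partial Y$ and $\partial Y'$ intersect, then $\min\{d_Y(\partial Y',\mu'),d_{Y'}(\partial Y,\mu')\}=O(1)$ for every complete marking $\mu'$ [Be].

**(M3)** On every infinite subset of $G\mu$, the function $d_Y(\mu,\cdot)$ is unbounded for some $Y$, possibly $Y=S$. This follows by passing to a convergent subsequence in the compactification of [DHS].

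**(M4)** $G$ has a bicombing whose paths fellow-travel synchronously when their endpoints are close, and project into $O(1)$-neighbourhoods of geodesics of $\mathcal C$ [DMS].

**Lemma 2.1.** *The following hold over $\mathbb Z$ and over $\mathbb F$.*

*(a) Let $v$ be a vertex of $X$. Every finite reduced cycle $y$ in $X$ bounds a finite chain that projects within $O(1)$ of the geodesics from $\pi(v)$ to $\pi(\operatorname{supp}y)$.*

*(b) There is a chain map $\Phi$ from the complex of all ordered tuples of vertices of $X$ to $C_*(X)$ that sends each ordered simplex of $X$ to itself. The chain $\Phi(v_0,\dots,v_q)$ projects within $O(1)$ of the geodesics between the $\pi(v_i)$.*

*Proof.* Let $f_k(w)$ be the $k$-th point of the combing path from $v$ to $w$. Since $X$ is contractible and cocompact, cycles of bounded diameter have fillings of bounded diameter. So the $f_k$ extend to chain maps, and consecutive ones are chain homotopic, all with uniformly bounded carriers. The map $f_0$ is constant, and $f_k$ is the identity on the vertices of $y$ for large $k$. Summing the homotopies gives (a). Part (b) follows from (a) by induction on $q$. ∎

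**Lemma 2.2.** *There is a constant $K$ with the following property. For every curve $v$ and all $R,d\ge0$, only finitely many simplices $e$ with $(e|v)\ge R+K$ lie within distance $d$ in $X$ of the set $\{f:(f|v)\le R\}$.*

*Proof.* Let $e,e'$ be two such simplices, within distance $d$ of $f,f'$ respectively. For large $K$ we have $(e|f)\le R+\delta_0$. Hence $|e|$, and likewise $|e'|$, is bounded in terms of $R$ and $d$.

By (1), the geodesics $[\pi e,\pi e']$ and $[\pi f,\pi f']$ are at distance at least $3$. So each proper subsurface $Y$ is cut by all vertices of at least one of them. In either case (M1) bounds $d_Y(\mu(e),\mu(e'))$ in terms of $d$. Now apply (M3). ∎

### 2.3 Non-filling subcomplexes

Let $\sigma$ be a multicurve, and $v$ a simplex of $\operatorname{Lk}\sigma$ with a curve in every component of $S\setminus\sigma$. Let $A_v\subset\operatorname{Lk}\sigma$ consist of the simplices $\tau$ for which some vertex of $\operatorname{Lk}\sigma$ has zero intersection with $\tau\cup v$.

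**Lemma 2.3.** *$A_v$ is contractible. If a reflection $r$ preserves $\sigma$ and $v$, then $A_v^r$ is $\mathbb F$-acyclic.*

*Proof.* $A_v$ is the union of the closed stars in $\operatorname{Lk}\sigma$ of the vertices disjoint from $v$. Finitely many such vertices cannot fill a component of $S\setminus\sigma$. So the subsurface they fill has a boundary curve in $\operatorname{Lk}\sigma$, and the intersection of their stars is a cone on that curve. The nerve theorem gives the first claim, and Smith theory gives the second. ∎

## 3. A maximum principle for pants decompositions

Fix a curve $c$ and write $i(x)$ for the geometric intersection number $i(x,c)$. The simplices of $\mathcal C$ outside $A_c$ are the multicurves that fill $S$ together with $c$. Each component of such a multicurve meets $c$. Let $\mathcal R_c$ be the set of reflections having $c$ as an oval.

**Lemma 3.1.** *A multicurve $\tau\notin A_c$ is invariant under some $r\in\mathcal R_c$ if and only if $i(x)\le2$ for all $x\in\tau$. In that case $r$ is unique and preserves each component of $\tau$.*

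*Proof.* Suppose $r\tau=\tau$, and use geodesics in an $r$-invariant metric. Each $x\in\tau$ meets $rx$ at a point of $c$, so $rx=x$. Then $r$ acts on the circle $x$ with exactly two fixed points, so $i(x)\le2$. The action of $r$ on the filling graph $c\cup\tau$ is determined, so $r$ is unique.

Conversely, consider the decomposition of $S$ into squares dual to $c\cup\tau$. Flip every square across its segment of $c$. This respects the gluings along the annulus of squares around $c$. It also respects the gluings along the annulus around $x\in\tau$, provided that this annulus has only one or two squares. The flips then define the required reflection. ∎

Call a multicurve *heavy* if it lies outside $A_c$ and has a component $x$ with $i(x)\ge3$.

**Proposition 3.2.** *Let $\mathcal P$ be a nonempty set of heavy pants decompositions, and suppose that $i$ is bounded on their components. Then some heavy multicurve with $\xi-1$ components lies in exactly one member of $\mathcal P$.*

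*Proof.* Suppose not. Call $x\in P$ a *loop* if it is a loop in the dual graph of $P$. Choose $P\in\mathcal P$ to maximize $\sum_{x\in P}3^{i(x)}$ and, subject to that, to have the fewest loops.

Let $x$ be a non-loop curve of some $P_1\in\mathcal P$. Let $S_x$ be the four-holed sphere containing $x$ obtained by cutting along $P_1\setminus x$. If $P_1\setminus x$ has a component with $i\ge3$, then $S_x$ contains a curve $x'\ne x$ such that
$$i(x')=0\quad\text{or}\quad(P_1\setminus x)\cup x'\in\mathcal P .$$
The first alternative occurs when $P_1\setminus x\in A_c$, and the second when $P_1\setminus x$ is heavy. Call $x'$ a *replacement* of $x$.

Let $b_1,\dots,b_4$ be the boundary curves of $S_x$. Every arc of $c\cap S_x$ meets $x\cup x'$, so
$$i(x)+i(x')\ge\tfrac12\sum_k i(b_k).\tag{2}$$
If $x$ and $x'$ induce the same partition of the four boundary circles, every arc meets $x\cup x'$ an even number of times. The right side of (2) can then be doubled.

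If equality holds in (2), every arc meets $x\cup x'$ exactly once. The arcs crossing $x$ are then seams in the two pairs of pants of $S_x\setminus x'$. (A *seam* is an arc joining two different boundary circles.) In particular these arcs form at most two parallel families. The same holds with $x$ and $x'$ exchanged.

Let $m>0$ be the least value of $i$ on the non-loop curves of $P$, and let $x$ be any non-loop curve with $i(x)=m$. Since $g\ge3$, there is another non-loop curve. So $P\setminus x$ has a component with $i\ge3$, whether $m\ge3$ or $m\le2$. Thus $x$ has a replacement $x'$, and $i(x')\le m$ by maximality. At most one side of $x$ contains an adjacent loop, again because $g\ge3$.

*Case 1: $i(b_k)\ge m$ for all $k$.* Then equality holds in (2), and $i(x')=i(b_k)=m$ for all $k$. The replacement gives another maximizer in $\mathcal P$ and changes the partition of the boundary circles. If some $b_k$ were a loop, this would reduce the number of loops. So no $b_k$ is a loop.

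*Case 2: the boundary curves are $a,b,y,y$, where $y$ is a loop with $i(y)<m$.* Here $a,b$ are non-loop curves, so $i(a),i(b)\ge m$. By (2), $i(x')\ge i(y)>0$, so $P'=(P\setminus x)\cup x'$ belongs to $\mathcal P$. The doubled form of (2) is impossible, so $x'$ separates $a$ from $b$ in $S_x$.

In $P'$ the curve $y$ is therefore not a loop, and $S_y$ has boundary curves $a,b,x',x'$. The multicurve $P\setminus\{x,y\}$ has a component with $i\ge3$, so $y$ has a replacement $y'$ in $P'$. Maximality gives $3^{i(y')}<3^m+3^{i(y)}$, so $i(y')\le m$. The two instances of (2) are
$$m+i(x')\ge\tfrac12\big(i(a)+i(b)\big)+i(y),\qquad i(y)+i(y')\ge\tfrac12\big(i(a)+i(b)\big)+i(x').$$
Their sum is $m+i(y')\ge i(a)+i(b)\ge2m$. Hence both are equalities, $i(a)=i(b)=m$, and $i(x')=i(y)$.

By the first equality, no arc of $c\cap S_x$ crosses $x$ twice, which forces $i(y)\ge m/2$. The pair of pants bounded by $a,y,x'$ therefore contains $m/2$ seams of type $ay$, $m/2$ of type $ax'$, and $i(y)-m/2$ of type $yx'$. The same holds with $b$ in place of $a$.

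By the second equality, an arc of $c\cap S_y$ crossing $y$ joins two boundary circles on the same side of $y'$. If $a$ and a copy of $x'$ were on the same side, counting seams would give $m/2=i(y)-m/2$, contrary to $i(y)<m$. So the arcs crossing $y$ join $a$ to $b$, or $x'$ to $x'$.

A seam of type $yx'$ thus continues across $y$ as a seam of the same type. By the first equality, it also does so across $x'$. Since $c$ is connected and meets $a$, there are no such seams. Hence $i(y)=m/2$, and the arcs of $c\cap S_y$ crossing $y$ form a single parallel family.

*Conclusion.* In both cases all non-loop neighbours of $x$ have $i=m$. By connectivity, the analysis applies to every non-loop curve of $P$. So $i=m$ on all non-loop curves and $i=m/2$ on all loops. In particular $m$ is even, and $m\ge4$ because $P$ is heavy.

Call a four-sided component of $S\setminus(c\cup P)$ a rectangle. Each side of a non-loop curve $x$ touches exactly $m-2>0$ rectangles. The arcs crossing $x$ form at most two parallel families, so at least $m-2$ intervals of $x\setminus c$ have rectangles on both sides. Each side of a loop $y$ touches exactly $m/2-1$ rectangles, and the single parallel family crossing $y$ matches all of these.

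Every rectangle therefore continues into a rectangle across both of its sides on $P$. The rectangles close up into an annular component of $S\setminus c$. This is impossible, since $c$ is a single essential curve and $g\ge3$. ∎

## 4. A vanishing theorem

In §§4–6 we assume $g\ge4$. Put $C=C_*(X,\partial X)$ and $C^r=C_*(X^r,\partial X^r)$. Let $\iota:\bigoplus_{r\in\mathcal R}C^r\to C$ be the sum of the inclusions, and let $D$ be its mapping cone:
$$D_j=C_j\oplus\bigoplus_rC^r_{j-1},\qquad\partial(w,\rho)=(\partial w+\iota\rho,\ \partial\rho).$$
This is a finite complex of finitely generated free $\mathbb FG$-modules. We call its standard basis elements *cells*. Each cell has an underlying simplex of $X$.

For a right $\Gamma$-module $V$ and a complex $E$ of left $\Gamma$-modules, $\operatorname{Tor}^\Gamma_j(V,E)$ denotes hyper-Tor. It is invariant under equivariant quasi-isomorphisms, and it equals $H_j(V\otimes_\Gamma E)$ when $E$ is free.

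**Lemma 4.1.** *Let $\Gamma$ be trivial, or let $\Gamma=G_r\cap G_c$ where $c$ is not an oval of $r$. Then $\operatorname{Tor}_j^\Gamma(V,C^r)=0$ for all $V$ and all $j\ge\xi-1$.*

*Proof.* Let $\beta$ be the multicurve of ovals and $b=|\beta|$. We first note:

(∗) An element of $G_r$ is trivial if it preserves a finite set of curves that together intersect every vertex of $\operatorname{Lk}\beta$.

Indeed, some power of it is a multitwist about $\beta$. Conjugation by $r$ inverts such multitwists, and $G$ is torsion-free.

Take the essential boundary curves of a regular neighbourhood of the geodesic union $\beta\cup c\cup rc$, and discard those in $\beta$. What remains is a multicurve $v\subset\operatorname{Lk}\beta$ invariant under $r$ and $\Gamma$. If it is empty, then $\Gamma$ is trivial by (∗). Whenever $\Gamma$ is trivial, let $v$ be any nonempty $r$-invariant simplex of $\operatorname{Lk}\beta$.

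Since $r$ permutes the components of $S\setminus\beta$ transitively, Lemma 2.3 applies to $A_v\subset\operatorname{Lk}\beta$. By (∗), the complex $E=C_*((\operatorname{Lk}\beta)^r,A_v^r)$ is $\Gamma$-free.

Put $V'=V\otimes_\Gamma\mathbb FG_r$. Apply Poincaré–Lefschetz duality to $X^r/G_r$ and to $X^r_\beta/G_r$, and then use (T2). This gives
$$\operatorname{Tor}^\Gamma_j(V,C^r)\cong H^{\xi-j}(G_r;V')\cong\operatorname{Tor}^\Gamma_{j-b}\big(V,C_*(X^r_\beta,\partial X^r_\beta)\big)\cong H_{j-b-1}(V\otimes_\Gamma E).$$

Simplices of $(\operatorname{Lk}\beta)^r$ correspond to systems of disjoint simple closed geodesics in the interior of the possibly non-orientable surface $S/r$. A maximal system, with $t$ two-sided and $u$ one-sided curves, cuts $S/r$ into $g-1$ pairs of pants. Thus $3g-3=b+2t+u$, and $t\ge g-2$ by connectivity. So $t+u\le2g-1-b$, and $E$ vanishes above degree $2g-2-b$.

The groups above therefore vanish for $j>2g-1$. Finally, $\xi-1>2g-1$ because $g\ge4$. ∎

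**Lemma 4.2.** *If $V$ is a $G$-module induced from a subgroup of some $G_c$, then $H_j(V\otimes_GD)=0$ for $j\ge\xi$.*

*Proof.* By induction in stages, it suffices to show that $\operatorname{Tor}_j^{G_c}(V_0,D)=0$ for every $G_c$-module $V_0$ and every $j\ge\xi$.

Let $D_c\subset D$ be the mapping cone formed using only the reflections in $\mathcal R_c$. The quotient $D/D_c$ is $\bigoplus_{r\notin\mathcal R_c}C^r$, shifted up by one degree. Its Tor vanishes in degrees $\ge\xi$, by Shapiro's lemma and Lemma 4.1.

By (T1), (T2) and Lemma 2.3, $D_c$ is equivariantly quasi-isomorphic to the mapping cone of
$$\bigoplus_{r\in\mathcal R_c}C_*(\mathcal C^r,A^r_c)\longrightarrow C_*(\mathcal C,A_c),$$
shifted up by one degree. By Lemma 3.1 this map is injective, and its cokernel $Q$ has the heavy multicurves as a basis. The group $G_c$ acts freely on this basis. Hence
$$\operatorname{Tor}_j^{G_c}(V_0,D_c)=H_{j-1}(V_0\otimes_{G_c}Q).$$

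This is zero for $j-1>n$. An $n$-cycle is an equivariant $V_0$-valued function on heavy pants decompositions, supported on finitely many orbits, whose sum around each heavy codimension-one face is zero. The function $i$ is bounded on its support. By Proposition 3.2, the support is empty. ∎

A possibly infinite chain is *bounded* if it is supported in some $B_R$. A *family of negligible sets* is a nonempty collection of sets of cells closed under subsets, finite unions, and bounded neighbourhoods in the metric of $X$.

**Proposition 4.3.** *Fix a family of negligible sets, and let $j\ge\xi$. Suppose $W$ is a bounded $j$-chain of $D$ and $\partial W$ has negligible support. Then $W=\partial U+W'$, where $U$ and $W'$ are bounded and $W'$ has negligible support.*

*Proof.* The argument is a version of the canonical reduction system construction for ultrafilters. Identify $G$ with an orbit of cells. In the Stone–Čech compactification of $G$, let $\Omega$ be the set of ultrafilters that contain a bounded set and contain no negligible set. It is locally compact, totally disconnected, and invariant under right translation.

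The module $C_c(\Omega)$ of compactly supported continuous $\mathbb F$-valued functions consists of the functions on $G$ with bounded support, modulo those with negligible support. So we must show that $H_j(C_c(\Omega)\otimes_GD)=0$ for $j\ge\xi$.

This vanishing passes to extensions and directed unions of modules. Let $O\subset\Omega$ be a maximal open invariant set such that it holds for $C_c(O)$. Suppose that $F=\Omega\setminus O$ is nonempty. We will find a nonempty, relatively open, invariant set $O'\subset F$ with $C_c(O')$ induced from a subgroup of some $G_c$. Lemma 4.2 and the exact sequence
$$0\to C_c(O)\to C_c(O\cup O')\to C_c(O')\to0$$
then contradict maximality.

If $F$ contains a principal ultrafilter, take $O'=G$. Otherwise define, for each proper subsurface $Y$, the closed set
$$F_Y=\{\omega\in F:\ \lim_{\gamma\to\omega}d_Y(\mu,\gamma^{-1}\mu)=\infty\}.$$
By (M1), $F_Y\gamma=F_{\gamma^{-1}Y}$.

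These countably many sets cover $F$. Otherwise some $\omega\in F$ would have all these limits finite, including the one for $Y=S$. A diagonal choice would then give an infinite subset of $G\mu$ on which each $d_Y(\mu,\cdot)$ is bounded, contradicting (M3). By Baire's theorem, some $F_Y$ has interior in $F$.

By (M2), if $F_Y\cap F_{Y'}\ne\emptyset$ then $\partial Y$ and $\partial Y'$ do not intersect. So the number of sets $F_Y$ with a common point is uniformly bounded. Choose a collection $\mathcal Y$ of largest cardinality for which $\bigcap_{Y\in\mathcal Y}F_Y$ has nonempty interior $I$ in $F$.

Let $\Gamma$ be the stabilizer of $\mathcal Y$. Then $\Gamma$ preserves $I$, and $I\gamma\cap I=\emptyset$ for $\gamma\notin\Gamma$ by maximality. So $C_c(IG)$ is induced from $\Gamma$. The group $\Gamma$ preserves the multicurve formed by the boundaries of the members of $\mathcal Y$, and hence fixes a curve. Take $O'=IG$. ∎

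## 5. Pushing cocycles to infinity

Call a set of cells *precompact* if it meets each $B_R$ in a finite set and, for each $T$, all but finitely many of its cells are covered by finitely many sets in which all Gromov products are at least $T$.

Every sequence of distinct cells of such a set has a subsequence converging to a point of $\mathcal{EL}$. The set of these limits, the *limit set*, is compact. Precompactness is preserved by finite unions and by bounded neighbourhoods in $X$. A cochain is *precompact* if its support is. Precompact cochains can be evaluated on bounded chains.

For a nonzero cochain $a$, put
$$\varphi_a(v)=\max_{e\in\operatorname{supp}a}(v|e).$$
This function is $1$-Lipschitz and nondecreasing along geodesics from $o$. It satisfies $\varphi_a(v)\le|v|$, with equality on $\operatorname{supp}a$.

**Proposition 5.1.** *There is a constant $\kappa$ with the following property. Let $R\ge0$, and let $a$ be a nonzero precompact cocycle of $D$ of degree $j\in\{\xi,\xi+1\}$ that vanishes on $B_{R+\kappa}$. Then $a=\delta q$, where $q$ is precompact and supported in $\{\varphi_a\ge R-O(1)\}$.*

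*Proof.* Write $\varphi=\varphi_a$. In Step 1 the constants $O(1)$ do not depend on $\kappa$, which we choose larger than all of them.

**Step 1.** *If $W$ is a bounded $j$-chain and $\partial W$ is supported in $\{\varphi\le R\}$, then $a(W)=0$.*

Declare a set negligible if it lies within bounded distance in $X$ of $\{\varphi\le R\}$. Adding a bounded boundary to $W$ changes neither $\partial W$ nor $a(W)$. So by Proposition 4.3 we may assume that $W$ has negligible support.

Put $R_1=R+K+\delta_0$, with $K$ from Lemma 2.2. By precompactness there are finitely many cells $v_k$ of $\operatorname{supp}a$ such that each cell of $\operatorname{supp}a$ has product at least $R_1$ with some $v_k$. A cell with $\varphi\ge R_1$ then has product at least $R+K$ with some $v_k$. By Lemma 2.2, $W$ has only finitely many cells in $\{\varphi\ge R_1\}$.

Write $W=(w,(\rho_r))$. If $X^r\subset\{\varphi\ge R_1\}$, then $\rho_r$ is a finite cycle of degree at least $\xi-1$, and it is nonzero for only finitely many such $r$. By Lemma 4.1 with $\Gamma$ trivial, $\rho_r$ bounds a finite chain in $C^r$. So we can remove these $\rho_r$ by adding a finite boundary to $W$.

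Call a chain *low* if it is supported in $\{\varphi\le R+O(1)\}$. The cocycle $a$ vanishes on low chains. The remaining $\rho_r$ are low, and hence so is $\partial w$ in $C$. Let $w_0$ be the finite part of $w$ in $\{\varphi\ge R_1\}$. Then $a(W)=a(w_0)$, where on the right we use the $C$-component of $a$, a cocycle on $(X,\partial X)$. As an absolute chain,
$$\partial w_0=y+b,$$
with $y$ low and $b$ supported in $\partial X$. Note that $\partial b=\partial y$ is low.

Send each vertex of $\partial X$ to a curve $x$ whose face $X_x$ contains it. For a simplex $e$ of $\partial X$, the set $\sigma(e)=\{x:X_x\cap e\neq\emptyset\}$ is a multicurve, because our triangulation is a barycentric subdivision. So this defines a simplicial map $\nu:\partial X\to\mathcal C$.

For each multicurve $\tau$, the set $M_\tau=\bigcup_{x\in\tau}X_x$ is contractible by (T1). Acyclic carriers give a chain map $\psi:C_*(\mathcal C)\to C_*(\partial X)$ with $\psi(\tau)\subset M_\tau$. They also give a chain homotopy $H$ from $\psi\nu$ to the identity with $H(e)\subset M_{\sigma(e)}$. All three maps move supports by $O(1)$ in $\mathcal C$.

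We claim that $\nu b$ is low. If $j=\xi+1$, it is zero for dimension reasons. If $j=\xi$, let $x$ be a vertex that does not occur in the low chain $\partial\nu b$. The simplices of $\nu b$ containing $x$ form the cone on an $(n-1)$-cycle of $\operatorname{Lk}x$. This is the top dimension of the link, and $n-1>2g-3$, so the cycle is zero by (T3). This proves the claim.

It follows that $\partial(w_0+Hb)=y+\psi\nu b+H\partial b$ is low. By Lemma 2.1(a), applied at a vertex projecting to $o$, it also bounds a finite low chain $u$. The finite cycle $w_0+Hb+u$ bounds in $X$, so $a$ vanishes on it. Since $a$ vanishes on $u$ and on chains in $\partial X$, we get $a(w_0)=0$.

**Step 2.** *For every $R'$ there is a finite cochain $q$, supported in $\{\varphi>R\}$, such that $a+\delta q$ vanishes on $B_{R'}$.*

The restriction of $a$ to $B_{R'}$ is finitely supported. Suppose it is not the restriction of such a $\delta q$. Then some linear functional on the finitely supported $j$-cochains on $B_{R'}$ kills all those restrictions but not that of $a$. This functional is a chain $W$ supported in $B_{R'}$, with $\partial W$ supported in $\{\varphi\le R\}$ and $a(W)=1$. That contradicts Step 1.

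**Step 3.** Put $T_k=R+k(\delta_0+1)$ and $a_0=a$. Step 2 gives finite cochains $q_k$, supported in $\{\varphi_{a_k}>T_k\}$, such that $a_{k+1}=a_k+\delta q_k$ vanishes on $B_{T_{k+1}+\kappa}$. We stop if some $a_k$ is zero. The sum $q=\sum q_k$ is finite on each ball, and $\delta q=a$.

There is a constant $K_0$ such that $\varphi_{a_k}\ge T_k-K_0$ on $\operatorname{supp}a_{k+1}$. Hyperbolicity and downward induction on $k$ give
$$\varphi_{a_k}\ge T_k-K_0-\delta_0\quad\text{on }\operatorname{supp}q_l,\quad\text{for all }l\ge k .$$
Each $a_k$ is precompact and $T_k\to\infty$, so $q$ is precompact. The case $k=0$ gives the bound on its support. ∎

## 6. Proof of Theorem A

Let $r_0$ be a reflection with $g+1$ ovals, so that $S$ is the double of a planar surface. Put $L=X^{r_0}$. Its fundamental class $[L]$ is a bounded $\xi$-cycle of $C$.

Choose a non-peripheral curve $s$ in one planar half. Compose the annular projection $e\mapsto\pi_s(\mu(e))$ with a quasi-isometry from the annular curve graph to $\mathbb R$. This gives a coarsely Lipschitz function $h$ on the simplices of $X$. By (M1), there is $T_*$ such that
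$$(e|e')\ge T_*\ \Longrightarrow\ |h(e)-h(e')|=O(1).\tag{3}$$

The product of the third power of the Dehn twist about $s$ and the inverse third power of the twist about $r_0s$ lies in $G_{r_0}$. Translating a finite gallery by the powers of this element gives a sequence $(e_k)_{k\in\mathbb Z}$ of $\xi$-simplices of $L$. Consecutive simplices share a codimension-one face not in $\partial L$, and $h(e_k)\to\pm\infty$ as $k\to\pm\infty$.

Regard $e_k\in C^{r_0}_\xi$ as a $(\xi+1)$-cell of $D$. Its indicator cochain $e_k^*$ is a cocycle, since $C^{r_0}_{\xi+1}=0$.

**Lemma 6.1.** *There are precompact $\xi$-cocycles $z_+,z_-$ of $C$ with disjoint limit sets and $z_\pm([L])=1$. There is also a precompact cochain $z$ of $C$ with $\delta z=z_++z_-$.*

*Proof.* Fix large numbers $J$ and $R$. Choose $k$ such that the gallery $e_k,e_{k+1},\dots$, with its shared faces, lies in $\{h\ge J\}$.

We claim that $e^*_k(W)=0$ for every bounded $(\xi+1)$-chain $W=(w,(\rho_r))$ whose boundary vanishes on $\{h\ge J\}$. Apply Proposition 4.3, calling a set negligible if $h$ is bounded above on it. A boundary of degree $\xi+1$ has no $C^{r_0}$-component, so $h$ is bounded above on $\operatorname{supp}\rho_{r_0}$. On the other hand, $\partial\rho_{r_0}$ vanishes on $\{h\ge J\}$, so the coefficient of $\rho_{r_0}$ is constant along $e_k,e_{k+1},\dots$. This coefficient is therefore zero, proving the claim.

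By the linear algebra of Step 2 above, there is a finite cochain $p$, supported in $\{h\ge J\}$, such that $e_k^*+\delta p$ vanishes on $B_{R+\kappa}$. By Proposition 5.1, $e_k^*+\delta p=\delta q$ with $q$ precompact. Then $\zeta_+=p+q$ satisfies $\delta\zeta_+=e_k^*$. By the support bound in Proposition 5.1 and by (3), $\zeta_+$ is supported in $\{h\ge J-O(1)\}$.

In the same way we obtain $l$ and a precompact $\zeta_-$, supported in $\{h\le-J+O(1)\}$, with $\delta\zeta_-=e_l^*$. For large $J$, the limit sets of $\zeta_+$ and $\zeta_-$ are disjoint by (3).

Let $z_\pm$ be the $C$-component of $\zeta_\pm$. It is a cocycle of $C$, and
$$z_\pm([L])=\zeta_\pm\big(\partial(0,[L])\big)=(\delta\zeta_\pm)(0,[L])=1 .$$

Summing the indicators of the shared faces between $e_l$ and $e_k$ gives a finite cochain $\zeta_0$ with zero $C$-component and $\delta\zeta_0=e_l^*+e_k^*$. So $\zeta=\zeta_++\zeta_-+\zeta_0$ is a precompact $\xi$-cocycle of $D$.

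By Proposition 4.3, with only the empty set negligible, $\zeta$ vanishes on all bounded cycles. By the same linear algebra, adding a finite coboundary makes $\zeta$ vanish on $B_\kappa$. Proposition 5.1 now shows that $\zeta$ is the coboundary of a precompact cochain. Let $z$ be the $C$-component of that cochain. ∎

Let $Z_\pm$ be the limit set of $z_\pm$. Let $Z$ be the union of $Z_+$, $Z_-$ and the limit set of $z$. These sets are compact, and $Z_+\cap Z_-=\emptyset$. We will show that $\dim Z\ge n+1$.

**Finite cycles near infinity.** A $j$-cochain on $(X,\partial X)$ is the same thing as a locally finite $(2\xi-j)$-chain of dual cells. Coboundary becomes boundary, and evaluation becomes intersection number. So we may view $z_\pm$ as $\xi$-cycles and $z$ as a $(\xi+1)$-chain.

Let a superscript $R$ denote truncation to $B_R$, and put
$$a_\pm=\partial z_\pm^R,\qquad y=\partial z^R+z_+^R+z_-^R .$$
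These are finite chains with $\partial y=a_++a_-$. They lie outside $B_{R-O(1)}$, in a fixed precompact set. After simplicial approximation, we regard them as ordered simplicial chains of $X$.

Linking number with $L$ is a class in $H^n(X\setminus L)$. For large $R$ its value on $a_+$ is $z_+([L])=1$.

**The linking class on $\mathcal{EL}$.** Fix a large $T$. Let $\mathcal V$ be the chain complex of tuples in $X^{(0)}\sqcup\mathcal{EL}$ all of whose Gromov products are at least $T$. For $\lambda\in\mathcal{EL}$ choose a vertex $v(\lambda)$ with $(v(\lambda)|\lambda)\ge T$, and let $v$ be the identity on vertices.

By Lemma 2.1(b) and (1), $\Phi v$ maps $\mathcal V$ to chains in $X\setminus L$. Pulling back the linking class gives an $n$-cocycle $\theta$ on $\mathcal V$ with $\theta(a_+)=1$ for large $R$. Its restriction to tuples in $\mathcal{EL}$ is an Alexander–Spanier cocycle, so it defines a class in $\check H^n(\mathcal{EL};\mathbb F)$.

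By precompactness, we can send each vertex $p$ of $y$ to a point $f(p)\in Z$ so that $(p|f(p))\to\infty$ uniformly as $R\to\infty$. Since $Z_+\cap Z_-=\emptyset$, for large $R$ we can also require $f$ to send the vertices of $a_\pm$ into $Z_\pm$. Then:

* the tuples of $fy$ and $fa_\pm$ have diameter tending to zero as $R\to\infty$;
* for large $R$, the prism homotopy from $a_+$ to $fa_+$ lies in $\mathcal V$, so $\theta(fa_+)=1$.

Thus $\theta$ is nonzero on arbitrarily fine cycles in the compact set $Z_+$. Hence its class in $\check H^n(\mathcal{EL};\mathbb F)$ is nonzero.

**The dimension of $Z$.** Suppose $\dim Z\le n$. Then $\check H^{n+1}(Z,Z_+\sqcup Z_-)=0$. So the class equal to $\theta$ on $Z_+$ and to $0$ on $Z_-$ extends to a class on $Z$, represented by a cocycle $\theta'$. For large $R$,
$$0=\theta'(\partial fy)=\theta'(fa_+)+\theta'(fa_-)=1 .$$
This contradiction shows that $\dim Z\ge n+1=3g-3$.

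**Nöbeling spaces.** If $\mathcal{EL}\cong N_k$, then $k\ge n+1$. The complement of an open neighbourhood of $N_k$ in $\mathbb R^{2k+1}$ is a closed subset of a countable union of affine $k$-planes, so it has dimension at most $k$. By Alexander duality, the neighbourhood has no reduced cohomology in degrees below $k$. By tautness, $\check H^n(N_k;\mathbb F)=0$. This contradicts $\check H^n(\mathcal{EL};\mathbb F)\ne0$, and proves Theorem A. ∎

**Proof of Corollary C.** Kopreski [Ko, §2.1] proves that a geodesic hyperbolic space whose boundary contains a compact set $Z$ has asymptotic dimension at least $\dim Z+1$. He also proves [Ko, §4.3] that $\mathcal{EL}$ embeds in the boundary of every hyperbolic cocompact arc and curve model on $S$. Apply these two results to the set $Z$ above. ∎

## 7. Proof of Theorem B

Now $g\ge3$, and coefficients are in $\mathbb Z$.

**Lemma 7.1.** *Every cocycle $\alpha$ on $X$ of degree at least $4g-5$, with arbitrary support, is the coboundary of a cochain whose support projects within $O(1)$ of $\pi(\operatorname{supp}\alpha)$.*

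*Proof.* Poincaré–Lefschetz duality is given by chain equivalences that move supports a bounded distance. So it suffices to prove the corresponding statement for locally finite cycles of $C=C_*(X,\partial X)$ in degrees at most $2g-1$.

By (T1)–(T3), the only homology of $C$ is $H_{2g-1}(C)=\tilde H_{2g-2}(\mathcal C)$. Broaddus [Br] (see also [CFP]) proved that this $\operatorname{Mod}(S)$-module is generated by one sphere, which can be described as follows. Take a chain of curves $c_1,\dots,c_{2g}$. Send each nonempty proper subset $I\subset\{1,\dots,2g\}$ to the barycentre of the essential boundary of a neighbourhood of $\bigcup_{i\in I}c_i$. Extend linearly over the barycentric subdivision of $\partial\Delta^{2g-1}$. (Broaddus draws the $c_i$ as loops through one point. His neighbourhoods contain ours, and nested subsurfaces have disjoint boundaries, so the two spheres are homotopic.)

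In the standard picture of a chain, a planar reflection $r$ preserves every $c_i$. The sphere therefore lies in $\mathcal C^r$. By (T1) and (T2), $H_{2g-1}(C)$ is generated over $\mathbb ZG$ by finitely many finite relative cycles $s_1,\dots,s_m$, each lying in the fixed set of a reflection.

The complex $C$ is free and has no homology below degree $2g-1$. So there is an equivariant map $H$ of degree one with $\partial H+H\partial=\mathrm{id}$ below degree $2g-1$. We can choose it so that in degree $2g-1$ the map $\mathrm{id}-\partial H-H\partial$ factors through the map $(\mathbb ZG)^m\to C_{2g-1}$ defined by the $s_i$. These maps move supports a bounded distance, so they extend to locally finite chains.

This settles the lower degrees. In degree $2g-1$ it reduces us to a locally finite sum of translates of the $s_i$. Group these translates by their reflections. Each group is a locally finite relative cycle in some $X^r$, and it bounds there because
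$$H^{\mathrm{lf}}_{2g-1}(X^r,\partial X^r)\cong H^{g-2}(X^r)=0 .$$
The sets $X^r$ form a locally finite family and have projections of diameter $O(1)$. The sum of the fillings is the required chain. ∎

We now adapt the argument of Bestvina and Mess [BM] to our non-compact boundary. Let $k\ge4g-6$ and let $A\subset\mathcal{EL}$ be closed. We show that $\check H^k(\mathcal{EL},A)=0$.

By tautness, a class in this group is represented by an Alexander–Spanier cochain $\theta$ and an open cover $\mathcal U$ with two properties. First, $\delta\theta=0$ on tuples lying in any member of $\mathcal U$. Second, $\theta=0$ on tuples lying in a member that meets $A$.

Let $N(\lambda)\ge0$ be the least integer for which $U_\lambda=\{\lambda':(\lambda'|\lambda)\ge N(\lambda)\}$ lies in a member of $\mathcal U$. Hyperbolicity gives
$$(\lambda'|\lambda)\ge N(\lambda)+\delta_0\ \Longrightarrow\ N(\lambda')\le N(\lambda)+\delta_0.\tag{4}$$
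Define coarsely Lipschitz functions on $\mathcal C$ by
$$F(v)=\sup_{\lambda\in\mathcal{EL}}\big[(v|\lambda)-N(\lambda)\big],\qquad F_A(v)=\sup_{\lambda\in A}\big[(v|\lambda)-N(\lambda)\big],$$
with $F_A=-\infty$ if $A$ is empty.

**Extending $\theta$ over $X$.** For each vertex $p$ of $X$, choose $f(p)\in\mathcal{EL}$ maximizing $(p|\cdot)$ to within $1$. Then $(f(p)|\lambda)\ge(p|\lambda)-O(1)$ for all $\lambda$. Order the vertices of $X$ and put $\alpha=f^*\theta$. This cochain is closed on $\{F\ge O(1)\}$ and zero on $\{F_A\ge O(1)\}$.

Take $T$ large; the constants $O(1)$ below do not depend on $T$. Let $\alpha_T$ be the truncation of $\alpha$ to $\{F\ge T\}$. Then $\delta\alpha_T$ is supported in $\{|F-T|\le O(1),\ F_A\le O(1)\}$. By Lemma 7.1, it is also the coboundary of a cochain supported in a set of that form. Subtracting this cochain from $\alpha_T$ gives a cocycle $\alpha'$ on $X$ with
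$$\alpha'=\alpha\ \text{ on }\{F\ge T+O(1)\},\qquad\operatorname{supp}\alpha'\subset\{F\ge T-O(1),\ F_A\le O(1)\}.$$

We claim that
$$\alpha'(e)=0\quad\text{whenever }(e|\lambda_0)\ge|e|-O(1)\text{ for some }\lambda_0\in A.\tag{5}$$
If $\alpha'(e)\ne0$, there is $\lambda$ with $|e|\ge(e|\lambda)\ge N(\lambda)+T-O(1)$. Then $(\lambda_0|\lambda)\ge N(\lambda)+T-O(1)$, so (4) gives $N(\lambda_0)\le N(\lambda)+\delta_0$. Hence $F_A(e)\ge T-O(1)$, which is impossible for large $T$.

**Coning off.** For each $\lambda$, choose a vertex $v(\lambda)$ with $|v(\lambda)|\ge N(\lambda)+2T$ and $(v(\lambda)|\lambda)\ge|v(\lambda)|-O(1)$. Let $v_*$ be a vertex projecting to $o$. Put $\theta'=\alpha'\circ\Phi\circ v$ and
$$\eta(\lambda_1,\dots,\lambda_k)=\alpha'\big(\Phi(v_*,v(\lambda_1),\dots,v(\lambda_k))\big).$$
Since $\alpha'$ is a cocycle, $\theta'=\delta\eta$. By Lemma 2.1(b) and (5), $\eta$ vanishes on tuples in $A$. So $\theta'$ represents zero in $\check H^k(\mathcal{EL},A)$.

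**Comparing $\theta$ and $\theta'$.** Call a tuple *small* if $(\lambda_i|\lambda_j)\ge N(\lambda_i)+2T$ for all $i,j$. By (4), every point has a neighbourhood in which all tuples are small. Also by (4), the numbers $N(\lambda_i)$ in a small tuple differ by at most $\delta_0$.

Take a small tuple $(\lambda_0,\dots,\lambda_q)$. By (1), every simplex $e$ in the $\Phi v$-image of the tuple, or of one of its faces, satisfies $(e|\lambda_0)\ge N(\lambda_0)+2T-O(1)$. So $\alpha'=\alpha$ on these simplices, and $f$ sends their vertices into $U_{\lambda_0}$. In particular $\theta'=\theta\circ f\Phi v$ on small tuples.

Assign to each small tuple the full tuple complex on its entries together with these $f$-images. This is an acyclic carrier for both $f\Phi v$ and the identity. It gives a chain homotopy $H$ between them with $H(\lambda_0,\dots,\lambda_q)$ supported in $U_{\lambda_0}$. Therefore $\theta-\theta'=\delta(\theta H)$ on small tuples, and $\theta H$ vanishes on small tuples in $A$. So $\theta$ represents zero.

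We have shown that $\check H^k(\mathcal{EL},A;\mathbb Z)=0$ for all closed $A$ and all $k\ge4g-6$. The space $\mathcal{EL}$ is separable, metrizable and finite-dimensional [Ga]. Its covering dimension therefore equals its integral cohomological dimension [Do]. Hence $\dim\mathcal{EL}\le4g-7$.

For $g=4$, Theorem A gives equality. For $g=3$, equality follows from the bound $\dim\mathcal{EL}\ge n$, which we recall how to deduce from Gabai's connectivity theorem.

A reflection $r$ acts freely on $\mathcal{EL}$. Indeed, a leaf of an invariant ending lamination would cross the ovals orthogonally at two points, and so would be closed. Since $\mathcal{EL}$ is $(n-1)$-connected, it receives an equivariant map from the antipodal $n$-sphere. Let $Z_0$ be the compact image. The $n$-th power of the class of the double cover $Z_0\to Z_0/r$ is nonzero, because it pulls back nontrivially to $\mathbb{RP}^n$. So $\dim Z_0\ge n$, which is $5$ when $g=3$. This proves Theorem B. ∎
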